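\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,enumerate}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thrm}{Theorem}[section]
\newtheorem{lemma}[thrm]{Lemma}
\newtheorem{prop}[thrm]{Proposition}
\newtheorem{cor}[thrm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\p}{\partial}
\newcommand{\Om}{\Omega}
\newcommand{\A}{\mathcal A}
\newcommand{\E}{\mathcal E}
\newcommand{\U}{\mathcal U}
\newcommand{\Cy}{\mathcal C}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}

\title[Unique continuation with unbounded drift]{Unique continuation for the linearized Navier-Stokes equations with unbounded drift: the sharp integrability condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
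We determine how integrable the drift $W$ must be for the stationary linearized Navier-Stokes system to have the unique continuation property. We prove that: (i) the property holds if $\int^\infty dq/\|W\|_{L^q}=\infty$, and in particular if $W\in BMO$; (ii) in dimension $n\ge 3$ it can fail under any weaker bound on the growth of $\|W\|_{L^q}$, with a divergence free drift and a smooth zero order term. In particular, Wolff's theorem on drifts in $L^n$ has no analogue for the Stokes system in any $L^q$ with $q<\infty$.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}\label{S:intro}

The subject of this paper is the unique continuation property for the system
\begin{equation}\label{LNS}
-\Delta u+(W\cdot\nabla)u+(u\cdot\nabla)W+Vu+\nabla p=0,\qquad \dv u=0,
\end{equation}
in a connected open set $\Om\subset\R^n$. Here the drift $W$ is a divergence free vector field and $V$ is a matrix. When $V=0$, this is the linearization at $W$ of the stationary Navier-Stokes equations. For rough $W$ the convective terms are understood as $\dv(u\otimes W+W\otimes u)$. We also consider the differential inequality
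\begin{equation}\label{ineq}
|\Delta u-\nabla p|\le \omega\,(|u|+|\nabla u|),\qquad \dv u=0,
\end{equation}
which includes the Oseen system. The question is how singular $W$, or $\omega$, can be if every solution that vanishes on an open set is to vanish identically.

For equations without a pressure the answer is classical. The method of weighted estimates goes back to Carleman \cite{C}, and Jerison and Kenig \cite{JK} used it to treat potentials in $L^{n/2}$. Wolff \cite{W1} proved unique continuation for $|\Delta u|\le A|u|+B|\nabla u|$ with $A\in L^{n/2}_{loc}$ and $B\in L^n_{loc}$, $n\ge3$. These are the scale invariant exponents. For variable coefficients and drifts in divergence form, see Koch and Tataru \cite{KT1}.

The Stokes system is more delicate. The pressure solves a second Laplace equation, so the half derivative which is lost in a Carleman estimate is lost twice. The basic result, due to Fabre and Lebeau \cite{FL}, gives unique continuation for bounded drifts. It has become a standard tool in the control theory of fluids, see \cite{Fa} and, for related global estimates, \cite{FGIP}. Regbaoui \cite{Re} and Lin, Uhlmann and Wang \cite{LUW} proved strong and quantitative versions, in which the coefficients may be singular at the point under consideration. To the best of our knowledge, it has remained open whether boundedness of the drift can be replaced by the scale invariant condition $W\in L^n_{loc}$, or by $W\in L^q_{loc}$ for some finite $q$.

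We show that for $n\ge3$ no finite $q$ suffices, and we find the exact threshold. It is expressed by the following hypothesis on a function $\omega\ge0$, which is assumed to be in $L^q_{loc}(\Om)$ for all $q<\infty$:
\begin{equation}\label{Y}
\text{every point of $\Om$ lies in a ball $D\Subset\Om$ such that}\quad \int_1^\infty\frac{dq}{1+\|\omega\|_{L^q(D)}}=\infty .
\end{equation}
Our first result extends the stationary theorem of Fabre and Lebeau to unbounded coefficients.

\begin{thrm}\label{pos}
Let $n\ge2$ and let $\omega$ satisfy \eqref{Y}. Suppose that $u\in H^1_{loc}(\Om)$ and $p\in L^2_{loc}(\Om)$ solve
\begin{equation}\label{divform}
-\Delta u+\nabla p=F+\dv G,\qquad \dv u=0,\qquad\text{where}\quad |F|+|G|\le\omega|u|.
\end{equation}
If $u$ vanishes on a nonempty open set, then $u\equiv0$ in $\Om$. The same is true if $u\in H^2_{loc}(\Om)$ and $p\in H^1_{loc}(\Om)$ satisfy \eqref{ineq}.
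\end{thrm}

The theorem applies to \eqref{LNS} whenever $|W|+|V|$ satisfies \eqref{Y}. By the John-Nirenberg inequality, this includes drifts in $BMO$, and hence in $W^{1,n}$. Our main result is that \eqref{Y} cannot be weakened.

\begin{thrm}\label{neg}
Let $n\ge3$, and let $\Theta:[1,\infty)\to[1,\infty)$ be a nondecreasing function with $\int_1^\infty dq/\Theta(q)<\infty$. There exist real $u,p,V\in C^\infty(\R^n)$, a real divergence free vector field $W$, and a function $\omega\ge|W|$, such that:
\begin{enumerate}[\rm(i)]
\item the system \eqref{LNS} holds in $\R^n$, and $V$ is bounded with all its derivatives;
\item $u\not\equiv0$, but $u$ and $p$ vanish on a half-space;
\item $\|\omega\|_{L^q(Q)}\le C\,\Theta(q)$ for every $q\ge1$ and every unit cube $Q$;
\item $|\Delta u-\nabla p|\le\omega|\nabla u|+C|u|$ in $\R^n$.
\end{enumerate}
\end{thrm}

The two theorems combine into the following characterization.

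\begin{cor}\label{cor}
Let $n\ge3$ and let $\Theta:[1,\infty)\to[1,\infty)$ be nondecreasing. The system \eqref{LNS} has the unique continuation property for all bounded $V$ and all divergence free $W$ with $\|W\|_{L^q}=O(\Theta(q))$ locally, if and only if
\[
\int_1^\infty\frac{dq}{\Theta(q)}=\infty .
\]
The same condition characterizes unique continuation for \eqref{ineq} under the local bound $\|\omega\|_{L^q}=O(\Theta(q))$.
\end{cor}

Thus the growth $q\log q$ is admissible, while $q(\log q)^{1+\varepsilon}$ is not. Unique continuation holds if $\exp(c|W|)$ is locally integrable for some $c>0$, and this is false for $\exp(c|W|^a)$ with $a<1$. Since the example is stationary, it is also a counterexample for the time dependent system. Conditions of Osgood type on the growth of $L^q$ norms are familiar from Yudovich's uniqueness theorem for the Euler equations \cite{Yu}. For the modulus of continuity of the leading coefficients, an Osgood condition was used in unique continuation by Tarama \cite{Ta}.

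We point out what is not proved here. We do not know whether the smooth term $Vu$ can be removed from Theorem \ref{neg}, and we make no claim of sharpness for $n=2$.

As in the classical counterexamples of Pli\'s \cite{Pl} and Meshkov \cite{Me}, our solution passes through a sequence of modes of increasing frequency. As in the examples of Wolff \cite{W2} and of Koch and Tataru \cite{KT2}, the singular coefficient is concentrated on small sets. The mechanism, however, is specific to the Stokes operator. Its characteristics are double, and as a result a drift of size one can double an arbitrarily high frequency $k$ over a distance of order one. We show that this drift can be confined to thin sheets, whose relative volume is a negative power of $k$. Between the sheets the solution is essentially a potential flow, which gains frequency by slipping in phase across the sheets. The slips are hidden under a second wave, which lives in the sheets and oscillates along them. This is where a third dimension is needed.

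The plan of the paper is as follows. Section \ref{S:pre} contains the notation and three preliminary estimates. Theorem \ref{pos} is proved in Section \ref{S:pos}. In Section \ref{S:app} we construct an approximate solution which doubles its frequency. In Section \ref{S:neg} we make it exact, and we prove Theorem \ref{neg}.

\section{Notations and preliminary results}\label{S:pre}

We write $B(x,r)$ for an open ball, $B_r=B(0,r)$, and $\|\cdot\|$ for the $L^2$ norm. We set
\[
\mathcal B(W,u)=(W\cdot\nabla)u+(u\cdot\nabla)W,\qquad \U h=\nabla\dv h-\Delta h .
\]
Solutions will be built from the classical Galerkin representation: for every smooth vector field $h$,
\begin{equation}\label{gal}
\dv\U h=0,\qquad -\Delta\,\U h+\nabla(\dv\Delta h)=\Delta^2h .
\end{equation}

Let $\phi(x)=e^{-\lambda|x|^2}$ and $\|f\|_\tau=\|e^{\tau\phi}f\|_{L^2(\R^n)}$. We use the standard Carleman estimate for the Laplacian, see \cite[Chapter VIII]{Ho} or \cite[Section 3]{LL}.

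\begin{prop}\label{hor}
There exist $\lambda,\tau_0,C\ge1$, depending only on $n$, such that for $\tau\ge\tau_0$ and every $w\in H^2(\R^n)$ with compact support in $\mathcal O=\{1/4<|x|<6\}$,
\[
\tau^{3/2}\|w\|_\tau+\tau^{1/2}\|\nabla w\|_\tau\le C\|\Delta w\|_\tau .
\]
\end{prop}

We fix this value of $\lambda$. The next lemma allows rough right-hand sides. Estimates of this type are known, see \cite{FL,IP}, and we include a short proof of the form that we need.

\begin{lemma}\label{rough}
Let $w,f_0,f_1,f_2\in L^2$ be supported in $\{1/2\le|x|\le5\}$, and suppose that $\Delta w=f_0+\dv f_1+\dv\dv f_2$. Set $\mathcal N=\|f_0\|_\tau+\tau\|f_1\|_\tau+\tau^2\|f_2\|_\tau$. Then, for $\tau\ge\tau_0$,
\[
\tau^{3/2}\|w\|_\tau\le C\mathcal N .
\]
If $f_2=0$, we also have $\tau^{1/2}\|\nabla w\|_\tau\le C\mathcal N$.
\end{lemma}

\begin{proof}
Let $\mu=2\tau\|\nabla\phi\|_\infty$ and $T=(\Delta-\mu^2)^{-1}$. Given $g\in L^2$, put $v=e^{\tau\phi}Tg\in H^2$. Testing the equation for $Tg$ with $e^{2\tau\phi}Tg$, we find
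\[
\int|\nabla v|^2+(\mu^2-\tau^2|\nabla\phi|^2)v^2=-\int e^{\tau\phi}gv .
\]
This bounds $\tau^2\|v\|+\tau\|\nabla v\|$ by $C\|g\|_\tau$. The equation then bounds $\|\nabla^2v\|=\|\Delta v\|$ in the same way. Hence $\tau^{2-d}\|\nabla^dTg\|_\tau\le C\|g\|_\tau$ for $d=0,1,2$. It follows that the function $w_1=Tf_0+\dv Tf_1+\dv\dv Tf_2$ satisfies
\[
\tau^2\|w_1\|_\tau\le C\mathcal N,\qquad\text{and}\qquad\tau\|\nabla w_1\|_\tau\le C\mathcal N\ \text{ if }f_2=0 .
\]
For $w_2=w-w_1$ we have $\Delta w_2=-\mu^2w_1$, so that $w_2\in H^2$. Choose $\eta\in C_0^\infty(\mathcal O)$ equal to one near $\{1/2\le|x|\le5\}$. Near $\supp\nabla\eta$ we have $w_2=-w_1$ and $\Delta w_1=\mu^2w_1$. The weighted Caccioppoli inequality therefore gives $\||\nabla\eta||\nabla w_2|\|_\tau\le C\tau\|w_1\|_\tau$. We conclude that $\|\Delta(\eta w_2)\|_\tau\le C\mathcal N$. Since $w=\eta w_1+\eta w_2$, the lemma follows from Proposition \ref{hor} applied to $\eta w_2$.
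\end{proof}

The last estimate says that, at frequency $\tau$, the size of $\omega$ is measured by its $L^q$ norm with $q=\log\tau$.

\begin{lemma}\label{gn}
There exists $C=C(n)$ such that for $q\ge2n$, $\tau\ge1$ and $v\in H^1(\R^n)$,
\[
\|\omega v\|\le C\tau^{n/q}\|\omega\|_{L^q}\big(\|v\|+\tau^{-1}\|\nabla v\|\big).
\]
\end{lemma}

\begin{proof}
The Gagliardo-Nirenberg inequality gives $\|v\|_{L^{2n/(n-1)}}\le C\|v\|^{1/2}\|\nabla v\|^{1/2}$. Interpolating with $L^2$, we obtain $\|v\|_{L^{2q/(q-2)}}\le C\|v\|^{1-n/q}\|\nabla v\|^{n/q}$, with $C$ independent of $q$. It remains to apply H\"older's inequality.
\end{proof}

\section{Proof of Theorem \ref{pos}}\label{S:pos}

Let $(u,p)$ solve \eqref{divform}. By the Sobolev embedding, $F,G\in L^2_{loc}$. For $A\Subset\Om$ we define
\[
\E(A)=\big\||u|+|p|+|F|+|G|\big\|_{L^2(A)} .
\]
We first show that smallness of order $e^{-N}$ propagates over a distance comparable to the reciprocal of $\|\omega\|_{L^{\log N}}$.

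\begin{lemma}\label{three}
There exist $c,\theta\in(0,1)$, depending only on $n$, with the following property. Let $D\Subset\Om$ be a ball, let $N\ge N_0(n,\E(D))$, and put $q=\log N$. Suppose that
\[
B(x_0,5r)\subset D,\qquad N^{-1}\le r\le1,\qquad r\|\omega\|_{L^q(D)}\le c .
\]
If $\E(B(x_0,r))\le e^{-N}$, then $\E(B(x_0,2r))\le e^{-2\theta N}$.
\end{lemma}

\begin{proof}
We rescale, replacing $u,p,G,F,\omega$ by the values of $u,rp,rG,r^2F,r\omega$ at $x_0+rx$. Then \eqref{divform} holds in $B_5$, and
\[
\|\omega\|_{L^q(B_5)}\le r^{-n/q}c\le e^nc .
\]
Let $\chi\in C_0^\infty(\{1/2<|x|<5\})$ satisfy $0\le\chi\le1$, with $\chi=1$ for $2/3\le|x|\le4$. Put $\tau=N$, and denote by $\mathcal R$ the $\|\cdot\|_\tau$ norm of $|u|+|p|+|F|+|G|$ restricted to $\supp\nabla\chi$.

We have $\Delta p=\dv F+\dv\dv G$ and $\Delta u=\dv(pI-G)-F$. We multiply these equations by $\chi$, and move $\chi$ inside the derivatives. The commutators have the form $f_0+\dv f_1$, with $\|f_0\|_\tau+\|f_1\|_\tau\le C\mathcal R$. Lemma \ref{rough} thus gives
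\begin{align*}
\tau^{3/2}\|\chi p\|_\tau&\le C\tau^2\|\omega\chi u\|_\tau+C\tau\mathcal R,\\
\tau^{3/2}\|\chi u\|_\tau+\tau^{1/2}\|\nabla(\chi u)\|_\tau&\le C\tau\big(\|\chi p\|_\tau+\|\omega\chi u\|_\tau+\mathcal R\big).
\end{align*}
Combining the two inequalities, we obtain
\begin{equation}\label{stokes}
\|\chi u\|_\tau+\tau^{-1}\|\nabla(\chi u)\|_\tau+\tau^{-1/2}\|\chi p\|_\tau\le C\|\omega\chi u\|_\tau+C\mathcal R .
\end{equation}
We now apply Lemma \ref{gn} to $e^{\tau\phi}\chi u$. Since $\tau^{n/q}=e^n$, it shows that $\|\omega\chi u\|_\tau$ is at most $Cc$ times the left-hand side of \eqref{stokes}. If $c$ is small this term can be absorbed, and we find
\[
\big\|\chi(|u|+|p|+|F|+|G|)\big\|_\tau\le C\tau^{1/2}\mathcal R .
\]
Write $\phi_s=e^{-\lambda s^2}$. In terms of the original functions, the hypothesis gives
\[
\mathcal R\le r^{-n/2}\big(e^\tau e^{-N}+e^{\tau\phi_4}\E(D)\big).
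\]
On $\{1\le|x|\le2\}$ we have $\chi=1$ and $\phi\ge\phi_2$. Scaling back, we conclude that
\[
\E(B(x_0,2r))\le e^{-N}+CN^{1/2}r^{-2}(1+\E(D))\,e^{-N(\phi_2-\phi_4)} .
\]
Since $r\ge1/N$, the lemma holds with $\theta=(\phi_2-\phi_4)/4$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{pos}]
The condition in \eqref{Y} passes to smaller balls. By connectedness, it is therefore enough to prove the following statement, for balls with an arbitrary common centre. If $D=B_{3R}\Subset\Om$ satisfies the condition in \eqref{Y} and $|D|\le1$, and if $u=0$ in $B_R$, then $u=0$ in $B_{2R}$.

In $B_R$ we have $F=G=0$, so $p$ is constant there. Subtracting this constant, we may assume that $\E(B_R)=0$. For large $j$ we define
\[
N_j=\theta^{-j},\qquad r_j=\min\Big\{\frac R4,\ \frac{c}{1+\|\omega\|_{L^{\log N_j}(D)}}\Big\}.
\]
Since $|D|\le1$, the norm $\|\omega\|_{L^q(D)}$ is nondecreasing in $q$, and \eqref{Y} gives $\sum r_j=\infty$. Let $s_j=r_j/2$ if $r_j\ge1/N_j$, and $s_j=0$ otherwise. We still have $\sum s_j=\infty$. We claim that for $j\ge j_0$ and $R\le\rho\le2R$,
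\begin{equation}\label{grow}
\E(B_\rho)\le e^{-N_j}\quad\Longrightarrow\quad\E(B_{\rho+s_j})\le e^{-N_{j-1}} .
\end{equation}
This is clear if $s_j=0$. Otherwise, we cover $B_{\rho+s_j}$ by at most $CN_j^n$ balls $B(x,2r_j)$ with $B(x,r_j)\subset B_\rho$. For these we have $B(x,5r_j)\subset D$. Lemma \ref{three} gives $\E(B_{\rho+s_j})\le CN_j^ne^{-2\theta N_j}\le e^{-\theta N_j}$, which is \eqref{grow}.

Given $j_1\ge j_0$, choose $j_2$ such that $s_{j_1}+\dots+s_{j_2}\ge R$. Starting from $\E(B_R)=0$, we apply \eqref{grow} for $j=j_2,j_2-1,\dots$, until the radius reaches $2R$. We obtain $\E(B_{2R})\le e^{-N_{j_1-1}}$. Letting $j_1\to\infty$ proves the first part of the theorem.

The argument applies without change to finitely many Stokes systems, if $|u|,|p|,|F|,|G|$ denote the lengths of the corresponding tuples. Now assume \eqref{ineq}, and set $f=-\Delta u+\nabla p$. The fields $u,\p_1u,\dots,\p_nu$ solve Stokes systems with right-hand sides $f,\p_1f,\dots,\p_nf$. Together they satisfy \eqref{divform}, with $C\omega$ in place of $\omega$. This proves the second part.
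\end{proof}

\section{An approximate solution which doubles its frequency}\label{S:app}

In this section $n=3$, and the three space variables are denoted by $(t,x,y)$. We also write $x_1=x$ and $x_2=y$. The construction depends on a large integer $\nu$. We set
\[
J=\nu^5,\qquad b=\nu^7,\qquad k=\nu^{10}=J^2,
\]
and we work on the cylinder $\Cy=\R\times(\R/\frac{2\pi}J\Z)^2$. We fix smooth functions $\chi,\kappa_0,\gamma$ on $\R$, independent of $\nu$, such that:
\begin{itemize}
\item $0\le\chi\le1$, with $\chi=0$ on $(-\infty,0]$ and $\chi=1$ on $[1,\infty)$;
\item $0\le\kappa_0'\le1$, with $\kappa_0=1$ on $(-\infty,3]$ and $\kappa_0=2$ on $[5,\infty)$;
\item $|\gamma|\le5$, with $\gamma=5$ on $[2,6]$ and $\gamma=-5$ outside $(1,7)$.
\end{itemize}
We then define
\[
\kappa(t)=k\kappa_0(t),\qquad K(t)=\int_0^t\kappa,\qquad\beta(t,y)=\gamma(t)-\nu^2\sin^2(Jy/2),
\]
\[
m_1=e^{-K+\nu\beta},\qquad m_2=e^{-K},\qquad m=m_1+m_2 .
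\]
The weight $m_1$ will be the size of the wave in the sheets, and $m_2$ that of the wave between them. We have $|\p^\alpha m|\le Ck^{|\alpha|}m$. The set $\{\beta\ge-4\}$ is contained in the union of sheets
\[
Y=\{|\sin(Jy/2)|\le3/\nu\},
\]
and direct differentiation gives
\begin{equation}\label{beta}
|\p^\alpha\beta|\le C\nu^{6|\alpha|},\qquad|\p^\alpha e^{\nu\beta}|\le Cb^{|\alpha|}e^{\nu\beta}\qquad\text{on }\{\beta\ge-4\}.
\end{equation}

The next lemma involves an integer $N$. Constants may depend on $N$ and on the order of differentiation, but never on $\nu$. We call a constant \emph{absolute} if it can be taken independent of $N$, once $\nu$ is large in terms of $N$.

\begin{lemma}\label{app}
Let $N\ge1$. For every sufficiently large $\nu$ there exist smooth real $u,p,W$ on $\Cy$, with $\dv u=\dv W=0$, such that the following hold. Here $R=-\Delta u+\mathcal B(W,u)+\nabla p$.
\begin{enumerate}[\rm(a)]
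\item For $t\le1$ and for $t\ge7$ we have $W=0$, $p=0$, $R=0$, and
\[
u=(\kappa/k)^2e^{-K}(\cos\kappa y,0,\sin\kappa y).
\]
\item For all $\alpha$ we have $|\p^\alpha W|\le Ck^{|\alpha|}$ and
\[
|\p^\alpha u|+k^{-1}|\p^\alpha p|+\nu^N|\p^\alpha R|\le Ck^{|\alpha|}m .
\]
\item $\supp W\subset Y$, and there is an absolute constant $C_0$ such that, on $\supp W$,
\[
|W|+k^{-1}|\nabla W|\le C_0,\qquad|u|\le C_0m,\qquad|\nabla u|\ge km/C_0 .
\]
\item At every point, $\max_{|\alpha|\le4}k^{-|\alpha|}|\p^\alpha u|\ge c\,k^{-1/2}m$.
\end{enumerate}
\end{lemma}

\begin{proof}
We call a function $f$ \emph{negligible} if $|\p^\alpha f|\le C\nu^{-N}k^{|\alpha|}m$ for all $\alpha$. We will often use the following observation. Suppose that $|\p^\alpha f|\le C\nu^{s}k^{|\alpha|}m_j$ for a fixed $s$, and that $f$ is supported in $\{\beta\le-1\}$ if $j=1$, or in $\{\beta\ge1\}$ if $j=2$. Then $f$ is negligible, because $m_j\le e^{-\nu}m$ on its support. We put $L=N+20$, denote by $e_t$ the unit vector in the direction $t$, and set
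\[
\chi_1=\chi(\beta+3),\qquad\chi_2=\chi(3-\beta),\qquad\zeta_1=(-1,i,0),\qquad\zeta_2=(-1,0,i).
\]
Note that $|\re(z\zeta_j)|=|z|$ for every complex $z$. The proof has five steps.

\medskip

\noindent\emph{Step 1: the wave between the sheets.} For $0\le y\le2\pi/J$, let
\[
S(t,y)=\sum_{d=0}^L\frac{K^{(d)}(t)}{d!}(-iy)^d=K-i\kappa y-\tfrac12\kappa'y^2+O(\nu^{-5}).
\]
Since $0\le\kappa'y^2\le4\pi^2$, the modulus of $e^{-S}$ is comparable to $m_2$, with absolute constants. We have $(\p_t-i\p_y)S=K^{(L+1)}(-iy)^L/L!$, and therefore
\[
|\p^\alpha\Delta e^{-S}|\le Ck^{2+|\alpha|}J^{-L}m_2 .
\]
We define
\[
h_2^0=k^{-2}\chi_2\,\re(e^{-S})\,e_t
\]
and extend it periodically in $y$. The extension is smooth. Indeed, for $t\le3$ and for $t\ge5$ we have $S=K-i\kappa y$ with $\kappa\in J\Z$. For $2\le t\le6$, the cut-off $\chi_2$ vanishes near $y\in\frac{2\pi}J\Z$. The derivatives of $\chi_2$ are supported in $\{2\le\beta\le3\}$, so $\Delta^2h_2^0$ is negligible. We also have
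\begin{equation}\label{bulk}
\U h_2^0=-(\kappa/k)^2\chi_2\re(\zeta_2e^{-S})+O(\nu^{-3}m_2).
\end{equation}

\medskip

\noindent\emph{Step 2: the wave in the sheets.} For $l\in\Z$ let
\[
t_l=l/J,\qquad k_l=J\lfloor\kappa(t_l)/J\rfloor,\qquad E_l(t)=e^{-K(t_l)-k_l(t-t_l)} .
\]
Then $k\le k_l\le2k$ and $k_{l+1}-k_l\in\{0,J\}$. For $|t-t_l|\le1/J$ we have $|\kappa-k_l|\le2J$, and hence $e^{-2}\le E_l/m_2\le e^2$. We define $a_l(t,y)=\sum_{d=0}^La^{(d)}$, where
\[
a^{(0)}=e^{\nu\beta(t_l,y)},\qquad a^{(d+1)}=\frac1{2k_l}\int_{t_l}^t(\p_t^2+\p_y^2)a^{(d)}\,dt .
\]
Consider the set where $|t-t_l|\le1/J$ and $\beta\ge-3$. Since $b^2/(kJ)=\nu^{-1}$, induction and \eqref{beta} give on this set
\[
|\p_t^{\alpha_1}\p_y^{\alpha_2}a^{(d)}|\le C\nu^{-d}J^{\alpha_1}b^{\alpha_2}e^{\nu\beta},\qquad a_l=(1+O(\nu^{-1}))e^{\nu\beta}.
\]
The function $H_l=E_la_l\cos k_lx$ satisfies $\Delta H_l=E_l\cos(k_lx)(\p_t^2+\p_y^2)a^{(L)}$. On the same set we thus have $|\p^\alpha\Delta H_l|\le C\nu^{14-L}k^{|\alpha|}m_1$.

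Let $\delta=10^{-3}$. We fix an even function $\Lambda\in C_0^\infty(-1,1)$, nonincreasing on $[0,1]$, such that $0\le\Lambda\le1$ and
\[
\Lambda(s)=1-|s|\qquad\text{for }\delta\le|s|\le1-\delta .
\]
With $\Lambda_l(t)=\Lambda(J(t-t_l))$ we define
\[
h_1^0=k^{-2}\chi_1\sum_l\Lambda_lH_l\,e_t .
\]
Up to a negligible function, $\Delta^2h_1^0$ is equal to
\begin{equation}\label{r0}
r^0=k^{-2}\chi_1\sum_l\big(\Lambda_l''''H_l+4\Lambda_l'''\p_tH_l+4\Lambda_l''\p_t^2H_l\big)e_t .
\end{equation}
In fact, the remaining terms contain either $\Delta H_l$ or a derivative of $\chi_1$. It is essential that no term of \eqref{r0} has fewer than two derivatives on $\Lambda_l$. For this reason $r^0$ has size $J^2m_1=km_1$, which is the size of a convective term with a bounded drift. For the same reason it is supported in
\[
\Sigma=\{\beta\ge-3\}\cap\bigcup_l\{|t-t_l|\le\delta/J\}.
\]
We also record that the field $v_l=k^{-2}\U(\chi_1\Lambda_lH_le_t)$ satisfies
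\begin{equation}\label{beam}
\p_x^2v_l=-k_l^2v_l,\qquad k_l^{-1}\p_xv_l=-(k_l/k)^2\chi_1\Lambda_lE_le^{\nu\beta}\re(i\zeta_1e^{ik_lx})+O(\nu^{-1}m_1).
\end{equation}

\medskip

\noindent\emph{Step 3: oscillatory expansions.} All corrections will be supported in $\Sigma$. We can therefore work separately in each slab $\mathcal S_l=\{|t-t_l|\le2\delta/J\}$, with constants that do not depend on $l$. Put $\rho_1=e^{\nu\beta}$ and $\rho_2=1$.

For $j=1,2$, we denote by $\A_j^s$ the class of real scalar or vector functions on $\mathcal S_l$ that are given as finite sums
\[
\sum_\mu f_\mu\,E_l\,e^{ik_l(\mu_1x+\mu_2y)},\qquad f_{-\mu}=\overline{f_\mu},\qquad|\p^\alpha f_\mu|\le C\nu^sb^{|\alpha|}\rho_j .
\]
Here $\mu\in(1,0)+2\Z^2$ if $j=1$, and $\mu\in(0,1)+2\Z^2$ if $j=2$. The set of frequencies $\mu$ may depend on $N$, but not on $\nu$. The class $\A_0^s$ is defined in the same way, with $\mu\in2\Z^2$, without the factor $E_l$, and with $\rho_0=1$. Each function is always considered together with its expansion.

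On $\A_j^s$, the gradient acts on the term of frequency $\mu$ as multiplication by $k_l(-1,i\mu_1,i\mu_2)$, modulo $\A_j^{s+7}$. On $\A_0^s$ the multiplier is $k_l(0,i\mu_1,i\mu_2)$. In particular,
\begin{equation}\label{prod}
\mathcal B(\A_0^s,\A_j^{s'})\subset\A_j^{s+s'+10},\qquad j=1,2 .
\end{equation}
The function $r^0$ belongs to $\A_1^{10}$. Its frequencies are $\pm(1,0)$, and its coefficients are bounded by an absolute constant times $k\rho_1$. Moreover, $h_j^0\in\A_j^{-20}$ and
\begin{equation}\label{lead}
\U h_j^0\in2\chi_j\re\big(A_j\zeta_jE_le^{ik_lx_j}\big)+\A_j^{-3},
\end{equation}
where
\[
A_1=-\frac{k_l^2}{2k^2}\sum_{|l'-l|\le1}\Lambda_{l'}\frac{E_{l'}}{E_l}\,a_{l'}\,e^{i(k_{l'}-k_l)x},\qquad A_2=-\frac{k_l^2}{2k^2}\,\frac{e^{-S-ik_ly}}{E_l}.
\]
On $\mathcal S_l\cap\supp\chi_j$ we have
\begin{equation}\label{env}
|\p^\alpha A_j|\le Cb^{|\alpha|}\rho_j,\qquad|A_j|\ \text{is comparable to $\rho_j$, with absolute constants}.
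\end{equation}
For $j=2$ this follows from the expansion of $S$ and from $|\kappa-k_l|\le2J$. For $j=1$, the lower bound holds because $\Lambda_l\ge1/2$ and $\Lambda_{l\pm1}\le2\delta$ on $\mathcal S_l$, while $E_{l\pm1}/E_l\le e^4$ on the support of $\Lambda_{l\pm1}$.

\medskip

\noindent\emph{Step 4: the drift.} We prove by induction that for each $d\ge0$ there exist
\[
h_j\in h_j^0+\A_j^{-30},\qquad\pi_j\in\A_j^0\quad(j=1,2),\qquad W\in\A_0^0,\quad\dv W=0,
\]
such that
\begin{equation}\label{ind}
\Delta^2h_j+\mathcal B(W,\U h_j)+\nabla\pi_j=r_j+\text{negligible},\qquad r_j\in\A_j^{10-3d}.
\end{equation}
The coefficients of $h_j-h_j^0$, $\pi_j$, $W$ and $r_j$ will be supported in $\Sigma$. Note that \eqref{lead} then holds for $\U h_j$ as well. For $d=0$ we take $h_j=h_j^0$, $\pi_j=0$, $W=0$, $r_1=r^0$ and $r_2=0$. Assume that \eqref{ind} holds for some $d$. We call a frequency \emph{resonant} if $|\mu|=1$.

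We first remove the resonant terms. Let $f$ be the coefficient of $r_1$ at $\mu=(1,0)$. At the cost of a negligible error, we may replace $f$ by $\chi(\beta+2)f$. Then $\chi_1=1$ on the support of $f$. Consider a drift of the form $2\re(we^{2ik_lx})$, with $w=(w_t,0,w_y)$. Its action on the leading term in \eqref{lead}, for $j=1$, has the frequencies $\pm(1,0)$ and $\pm(3,0)$. To leading order, the coefficient at $(1,0)$ is
\[
k_l\overline{A_1}\Big[(w\cdot\overline{\zeta_1})\,\overline{\zeta_1}+\big(\overline{\zeta_1}\cdot(0,2i,0)\big)w\Big]=k_l\overline{A_1}\,(3w_t,\,iw_t,\,2w_y).
\]
The vectors $(3,i,0)$, $(0,0,2)$ and $\zeta_1$ form a basis of $\mathbb C^3$. Hence there are unique functions $w_t,w_y,\varpi$ such that
\[
k_l\overline{A_1}\,(3w_t,\,iw_t,\,2w_y)+k_l\,\varpi\,\zeta_1=-f .
\]
By \eqref{env}, they satisfy $|\p^\alpha w|\le C\nu^{-3d}b^{|\alpha|}$ and $|\p^\alpha\varpi|\le C\nu^{-3d}b^{|\alpha|}\rho_1$. We add $2\re(\varpi E_le^{ik_lx})$ to $\pi_1$. To $W$ we add the divergence free field
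\[
2\re\operatorname{curl}\Big(-\frac{(0,1,0)\times w}{2ik_l}\,e^{2ik_lx}\Big)\in2\re(we^{2ik_lx})+\A_0^{-3d-3}.
\]
By \eqref{prod}, this cancels the resonant part of $r_1$ modulo $\A_1^{7-3d}$. The new drift also acts on the second wave. Modulo $\A_2^{7-3d}$, however, it produces there only the frequencies $(\pm2,\pm1)$, which are not resonant.

We treat the coefficient of $r_2$ at $(0,1)$ in the same way, with $x$ and $y$ interchanged. The cut-off is now $\chi(2-\beta)$, on whose support $\chi_2=1$. After these two corrections we have $r_j\in\A_j^{10-3d}$, and modulo $\A_j^{7-3d}$ it has no resonant term.

Next, for each nonresonant term $f_\mu E_le^{ik_l(\mu_1x+\mu_2y)}$ of $r_j$, we add to $h_j$
\[
-k_l^{-4}(1-|\mu|^2)^{-2}f_\mu E_le^{ik_l(\mu_1x+\mu_2y)} .
\]
The sum of these corrections lies in $\A_j^{-30-3d}$. Its bi-Laplacian cancels the nonresonant terms modulo $\A_j^{7-3d}$, and its contribution to $\mathcal B(W,\U h_j)$ lies in $\A_j^{-3d}$. All these operations are local, so the supports remain in $\Sigma$. This proves \eqref{ind} for $d+1$.

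We stop when $10-3d\le-N$, and we set
\[
h=h_1+h_2,\qquad u=\U h,\qquad p=\dv\Delta h+\pi_1+\pi_2 .
\]
Then (b) follows from \eqref{gal} and \eqref{ind}. For $t\le1$ and for $t\ge7$ we have $\beta\le-5$, so that $h=h_2^0=k^{-2}e^{-K}\cos(\kappa y)e_t$. This gives (a). We have $\supp W\subset\Sigma\subset Y$. Modulo $\A_0^{-3}$, the drift is the field $2\re(we^{2ik_lx})$ obtained at $d=0$, and $|w|$ is bounded by an absolute constant. Together with \eqref{lead} and \eqref{env}, this gives the upper bounds in (c).

\medskip

\noindent\emph{Step 5: lower bounds.} In a slab $\mathcal S_l$, \eqref{lead} gives, for $j=1,2$,
\[
k_l^{-1}\p_{x_j}u=2\chi_j\re\big(iA_j\zeta_jE_le^{ik_lx_j}\big)+O(\nu^{-3}m).
\]
We take $j=1$ where $\beta\ge0$, and $j=2$ where $\beta\le0$. In both cases $\chi_j=1$ and $m_j\ge m/2$. By \eqref{env} we obtain $|\nabla u|\ge km/C_0$. This completes the proof of (c), and proves (d) in the slabs.

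Between $\mathcal S_l$ and $\mathcal S_{l+1}$ there are no corrections. There we have $u=\U h_2^0+v_l+v_{l+1}$, and $\U h_2^0$ does not depend on $x$. If $\beta\le0$, then (d) follows from \eqref{bulk} and the identity
\[
(\p_x^2+k_l^2)(\p_x^2+k_{l+1}^2)u=k_l^2k_{l+1}^2\,\U h_2^0 .
\]
Suppose that $\beta\ge0$. If $k_l=k_{l+1}$, the leading terms in \eqref{beam} for $l$ and $l+1$ have the same phase, and hence $|\p_xu|\ge ckm$. Otherwise, we write $\{l,l+1\}=\{l_1,l_2\}$ with $\Lambda_{l_1}\ge1/2$ at the given point, and we use
\[
\p_x(\p_x^2+k_{l_2}^2)u=(k_{l_2}^2-k_{l_1}^2)\,\p_xv_{l_1}.
\]
By \eqref{beam}, the right-hand side has length at least $cJk^2m=ck^{5/2}m$. This proves (d).
\end{proof}

\section{Proof of Theorem \ref{neg}}\label{S:neg}

We would like to absorb the error $R$ into the term $Vu$. The difficulty is that $u$ may have zeros. We therefore first move the error to a set on which $u$ is not too small. By Lemma \ref{app}(d), such a set can be found in every cube of a very fine grid.

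\begin{prop}\label{stage}
There is a constant $C_1$ with the following property. For each $M\ge1$ there exists $\nu(M)$ such that, for every integer $\nu\ge\nu(M)$, there are smooth real $u,p,W,V$ on $\Cy$ which solve \eqref{LNS}, with $\dv W=0$, and satisfy:
\begin{enumerate}[\rm(a)]
\item $p$, $W$ and $V$ vanish for $t\notin(0,8)$, and for some $0<c_\nu\le e^{-k}$,
\[
u=\begin{cases}e^{-kt}(\cos ky,0,\sin ky),&t\le0,\\ c_\nu e^{-2k(t-8)}(\cos2ky,0,\sin2ky),&t\ge8;\end{cases}
\]
\item $|W|\le C_1\mathbf 1_Y$ and $|\mathcal B(W,u)|\le C_1\mathbf 1_Y|\nabla u|$;
\item for $|\alpha|\le M$ and $0\le t\le8$,
\[
|\p^\alpha V|\le\nu^{-M},\qquad|\p^\alpha u|+|\p^\alpha p|+|\p^\alpha W|\le e^{6\nu}.
\]
\end{enumerate}
\end{prop}

\begin{proof}
Let $u,p,W,R$ be given by Lemma \ref{app} with $N=100(M+2)$. We divide $\Cy$ into cubes of side $r=2\pi k^{-2}$. The weight $m$ varies by at most a bounded factor on each of them.

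\medskip

\noindent\emph{Step 1.} On a cube $Q$, let $P$ be the Taylor polynomial of $u$ of degree four at the centre. By Lemma \ref{app}(b), we have $|u-P|\le C(kr)^5m\le Ck^{-5}m$ on $Q$. By Lemma \ref{app}(d) and the equivalence of norms on polynomials,
\[
\sup_Q|P|\ge ck^{-1/2}(kr)^4m\ge ck^{-9/2}m .
\]
A polynomial of degree four exceeds half of its supremum on some closed ball in $Q$ of radius $c_1r$, where $c_1>0$ is a numerical constant. For large $\nu$ we thus have $|u|\ge2k^{-5}m$ on this ball. Let $\sigma\ge0$ be the sum over all cubes of rescaled copies of a fixed bump function, supported in these balls and equal to one on their concentric halves.

\medskip

\noindent\emph{Step 2.} For $g\in H^2(\Cy)$ we set $\|g\|_*^2=\sum_{d=0}^2r^{2d-4}\|\nabla^dg\|^2$. On each cube we apply the Poincar\'e inequality modulo affine functions, and we control the affine part on the ball where $\sigma=1$. Summing, and using $\|\nabla^2g\|=\|\Delta g\|$, we find
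\begin{equation}\label{coerc}
\|g\|_*^2\le C\Big(\|\Delta g\|^2+r^{-4}\int\sigma|g|^2\Big).
\end{equation}
Let $\mathcal Lh=\Delta^2h+\mathcal B(W,\U h)$. The bounds on $m$ and $W$ give
\[
m^{-1}\mathcal L(mg)=\Delta^2g+\sum_{|\alpha|\le3}c_\alpha\p^\alpha g,\qquad|\p^{\alpha'}c_\alpha|\le Ck^{4-|\alpha|+|\alpha'|}.
\]
After one integration by parts in the terms of order three, the bilinear form associated with the last sum is bounded by $Ckr\|g\|_*\|\tilde g\|_*$. Since $kr\to0$ as $\nu\to\infty$, \eqref{coerc} and the Lax-Milgram theorem provide a real solution $g\in H^2(\Cy)$ of
\[
m^{-1}\mathcal L(mg)+r^{-4}\sigma g=-R/m,\qquad\|g\|\le Cr^4\|R/m\|\le Cr^4\nu^{-N}.
\]
After rescaling by $r$, this system has principal part $\Delta^2$, and its coefficients are bounded in $C^\infty$ uniformly in $\nu$. Interior estimates then give
\begin{equation}\label{gbd}
|\p^\alpha g|\le C\nu^{-N}k^{2|\alpha|}.
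\end{equation}

\medskip

\noindent\emph{Step 3.} Fix $\eta\in C_0^\infty(0,8)$ equal to one on $[1/2,15/2]$, and define
\[
\tilde h=\eta(t)mg,\qquad\tilde u=u+\U\tilde h,\qquad\tilde p=p+\dv\Delta\tilde h .
\]
Both $R$ and $W$ vanish where $\eta\ne1$. By \eqref{gal}, the new error is therefore
\[
\tilde R=-\Delta\tilde u+\mathcal B(W,\tilde u)+\nabla\tilde p=-r^{-4}\eta\sigma mg+[\Delta^2,\eta](mg).
\]
It is supported in $\supp\sigma\cup\supp\eta'$. On $\supp\eta'$ we have $|u|\ge m/2$, by Lemma \ref{app}(a). From Step 1 and \eqref{gbd} we obtain
\[
|\tilde u|\ge k^{-5}m\ \text{ on }\supp\tilde R,\qquad|\p^\alpha\tilde u|\le Ck^{2|\alpha|}m,\qquad|\p^\alpha\tilde R|\le C\nu^{-N}k^{8+2|\alpha|}m .
\]
We let $V=-|\tilde u|^{-2}\,\tilde R\otimes\tilde u$ where $\tilde u\neq0$, and $V=0$ elsewhere. Then $V$ is smooth, $V\tilde u=-\tilde R$, and
\[
|\p^\alpha V|\le C\nu^{-N}k^{13+7|\alpha|}.
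\]
Thus $(\tilde u,\tilde p,W,V)$ solves \eqref{LNS}. Part (a) holds with $c_\nu=4e^{-K(8)}$. Part (b) follows from Lemma \ref{app}(c), which by \eqref{gbd} remains true for $\tilde u$ with $2C_0$ in place of $C_0$. Finally, (c) follows from our choice of $N$, since $m\le2e^{5\nu}$ for $t\ge0$.
\end{proof}

It remains to place rescaled copies of this solution one after the other.

\begin{proof}[Proof of Theorem \ref{neg}]
It suffices to consider $n=3$. For $n>3$ we add zero components, and variables on which nothing depends.

We first choose the lengths of the copies. Let
\[
\delta_j=\frac1{j^2}\sum_{l=1}^j\frac l{\Theta(l)}\le1 .
\]
Exchanging the order of summation gives $\sum_j\delta_j\le2\sum_l1/\Theta(l)<\infty$. Keeping only the terms with $l\le q$, we also find
\begin{equation}\label{delta}
\delta_j^{-1}\le8\,\Theta(q)\max\{1,j/q\}^2\qquad\text{for all }j,q\ge1 .
\end{equation}
In particular, $\delta_j\ge cj^{-2}$. We set
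\[
\nu_j=\big\lceil(2^j\delta_j)^{1/10}\big\rceil,\qquad\ell_j=2^{-j}\nu_j^{10}.
\]
If $j_0$ is large, then for $j\ge j_0$ we have
\[
2^{j/11}\le\nu_j\le2^{1+j/10},\qquad\delta_j\le\ell_j\le2\delta_j ,
\]
and we can choose $M_j\to\infty$ such that $\nu_j\ge\nu(M_j)$. Let $(u_j,p_j,W_j,V_j)$ and $Y_j$ be given by Proposition \ref{stage} with $\nu=\nu_j$ and $M=M_j$, and extended periodically to $\R^3$. Define
\[
T_{j_0}=0,\qquad T_{j+1}=T_j+8\ell_j,\qquad\varepsilon_{j_0}=1,\qquad\varepsilon_{j+1}=c_{\nu_j}\varepsilon_j .
\]
Then $T=\lim T_j$ is finite. For $T_j\le t<T_{j+1}$ we put
\[
u=\varepsilon_ju_j,\quad p=\varepsilon_j\ell_j^{-1}p_j,\quad W=\ell_j^{-1}W_j,\quad V=\ell_j^{-2}V_j,\quad\omega=C_1\ell_j^{-1}\mathbf 1_{Y_j},
\]
where the right-hand sides are evaluated at $\ell_j^{-1}(t-T_j,x,y)$. For $t<0$ we use the same formulas with $j=j_0$, except that we take $\omega=0$. For $t\ge T$ we let all these functions be zero.

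Since $\nu_j^{10}/\ell_j=2^j$, the $j$-th copy begins at frequency $2^j$ and ends at frequency $2^{j+1}$. By Proposition \ref{stage}(a), consecutive copies match to infinite order. We thus have a nontrivial smooth solution of \eqref{LNS} in $\{t<T\}$.

Fix $\alpha$, and let $j$ be large. In the $j$-th slab, Proposition \ref{stage}(c) gives
\begin{gather*}
|\p^\alpha u|+|\p^\alpha p|+|\p^\alpha(u\otimes W)|\le C\ell_j^{-1-|\alpha|}\exp\big(12\nu_j-\nu_{j-1}^{10}\big),\\
|\p^\alpha V|\le\ell_j^{-2-|\alpha|}\nu_j^{-M_j}.
\end{gather*}
Both bounds tend to zero as $j\to\infty$. Hence $u$, $p$, $V$ and $u\otimes W$ are smooth across $\{t=T\}$, and \eqref{LNS} holds in $\R^3$. This proves (i) and (ii). The inequality $|W|\le\omega$ and part (iv) follow from Proposition \ref{stage}(b).

Finally, let $Q$ be a unit cube. The part of $Q$ which lies in the $j$-th slab and on which $\omega\neq0$ has measure at most $C/\nu_j$. Using \eqref{delta} and the inequality $\max\{1,s\}^2\le C2^{s/22}$, we obtain
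\[
\int_Q\omega^q\le C\sum_{j\ge j_0}\Big(\frac{C_1}{\delta_j}\Big)^q2^{-j/11}\le\big(C\Theta(q)\big)^q\sum_{j\ge j_0}2^{-j/22}.
\]
This is (iii). It also shows that $W$ is the sum, in $L^1_{loc}$, of the smooth divergence free fields supported in the individual slabs. Therefore $\dv W=0$ in $\R^3$, and the proof is complete.
\end{proof}

\end{document}
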